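\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title{Coderived categories and greatly Mahlo cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ftwo}{\mathbb{F}_2}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\clH}{\mathcal{H}}
\newcommand{\Htp}{\mathbf{K}}
\newcommand{\Comp}{\mathbf{C}}
\newcommand{\Dco}{\mathbf{D}^{\mathrm{co}}}
\newcommand{\AcP}{\mathrm{Ac}^{\mathrm{P}}}
\newcommand{\AcB}{\mathrm{Ac}^{\mathrm{B}}}
\newcommand{\ModR}{\hbox{\rm Mod-}R}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\rest}{{\restriction}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\otp}{otp}

\theoremstyle{plain}
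\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem{expl}[thm]{Example}

\begin{document}

\begin{abstract}
The coderived category of a ring, or of a Grothendieck category, has
two definitions, due to Positselski and to Becker, and it has been an
open problem whether they agree. We prove that they always agree if
the constructible universe contains no greatly Mahlo cardinal, and
that they differ for an explicit Boolean ring if a greatly Mahlo
cardinal exists. So the existence of a counterexample is
equiconsistent with the existence of a greatly Mahlo cardinal. The
same holds for the existence of a thick class of modules which is
closed under direct sums but not under filtered colimits.
\end{abstract}

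\maketitle

\section*{Introduction}

The aim of this paper is to decide when the coderived category of a
ring $R$, defined as a Verdier quotient of the homotopy category
$\Htp(\ModR)$, is equivalent to the homotopy category of complexes of
injective modules.

\smallskip

Coderived categories replace ordinary derived categories in several
duality theories, notably Koszul duality~\cite{P1} and Grothendieck
duality~\cite{Kr1,P3}. They have been defined in two ways.
Positselski~\cite{P1} divides $\Htp(\ModR)$ by the localizing
subcategory generated by the total complexes of short exact sequences
of complexes. Becker~\cite{Be}, following Krause~\cite{Kr1}, divides by
all complexes which admit no non-zero morphism to a complex of
injective modules. The first definition is elementary and makes sense
in any exact category with exact coproducts. The second always
produces a well generated triangulated category, namely
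$\Htp(\Inj R)$; see~\cite{Be,Kr2,N2,PS}. This raises the following
question, which is discussed in~\cite[\S 7]{P2} and~\cite[\S 9]{PS}:

\begin{quote}
Do the two definitions give the same category for every ring, or even
for every Grothendieck category?
\end{quote}

The answer is known to be positive if countable direct sums of
injective modules have finite injective dimension~\cite[\S 3.7]{P1}.
This covers noetherian rings and many coherent ones~\cite{P3}. To our
knowledge, neither a general proof nor a counterexample has been
found.

The difficulty lies in the size of $\Htp(\ModR)$.
\v S\v tov\'\i\v cek~\cite{St} proved that this category is locally well
generated, so that every localizing subcategory generated by a set is
the kernel of a Bousfield localization. But unless $R$ is right pure
semisimple, $\Htp(\ModR)$ is not itself generated by a set~\cite{St} and
does not satisfy Brown representability~\cite{MS}. Positselski's
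subcategory is given by a proper class of generators, and the general
theory says little about such subcategories; compare~\cite{CN}.

\smallskip

We show that the question is one about large cardinals, and we
determine which ones. If $\lambda$ is a greatly Mahlo cardinal, for
example a weakly compact one, then the two definitions differ for the
ring of continuous functions $\lambda+1 \to \Ftwo$
(Theorem~\ref{thm:counter}). If G\"odel's constructible universe $L$
has no greatly Mahlo cardinal, they agree for every Grothendieck
category (Theorem~\ref{thm:main}). A positive answer is therefore
consistent with ZFC, while a negative answer is equiconsistent with a
greatly Mahlo cardinal. Under $V=L$, a counterexample exists if and
only if such a cardinal does.

Both halves come from a more basic question. Suppose that a class of
modules is closed under direct sums and has the two-out-of-three
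property for short exact sequences. Must it be closed under filtered
colimits? For chains of length $\aleph_n$ with $n$ finite this is clear,
since their colimits have finite resolutions by direct sums. From
$\aleph_{\omega+1}$ on there are no such resolutions in general, by
Mitchell's theorem~\cite{Mi}. We will see that, in $L$, the first
length at which the answer changes is the least greatly Mahlo
cardinal. As a by-product, we find that large cardinals also affect
whether modules of type $\mathrm{FP}_\infty$ are characterized by the
commutation of $\Ext$ with direct sums.

Our methods owe much to the set theory of derived limits. The failure
of derived limits to commute with direct sums was studied by
Marde\v si\'c and Prasolov~\cite{MP}. Bergfalk and
Lambie-Hanson~\cite{BL1,BL2} showed that weak compactness can force
higher limits to vanish, whereas square principles in $L$ make them
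non-zero; see also~\cite{BBM}. On the constructible side we rely on
Jensen's work~\cite{Jen}. We do not treat the dual problem for
contraderived categories of modules.

\section{Preliminaries}
\label{sec:prelim}

Let $\A$ be a cocomplete abelian category with exact filtered
colimits, in short an AB5 category. A \emph{filtration} of $X \in \A$ is
a continuous increasing chain of subobjects
$(X_\alpha \mid \alpha \le \sigma)$ with $X_0 = 0$ and $X_\sigma = X$. We
then call $X$ a \emph{transfinite extension} of the objects
$X_{\alpha+1}/X_\alpha$.

\begin{defn}
A class $\C \subseteq \A$ is \emph{$\Sigma$--thick} if it is closed under
isomorphisms and coproducts, and contains all terms of a short exact
sequence whenever it contains two of them.
\end{defn}

Such a class is closed under summands. Indeed, if $X \amalg Y \in \C$ and
$Z = (X \amalg Y)^{(\omega)}$, there is an exact sequence
$0 \to X \to Z \to Z \to 0$.

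We write $\Comp(\A)$ for the category of complexes and $\Htp(\A)$ for the
homotopy category. A short exact sequence in $\Comp(\A)$ is a bicomplex
with three columns, and its total complex is called its
\emph{totalization}.

\begin{defn}
Let $\A$ be a Grothendieck category.
\begin{enumerate}
\item $\AcP(\A)$ is the smallest localizing subcategory of $\Htp(\A)$
containing all totalizations. The Verdier quotient
$\Dco(\A) = \Htp(\A)/\AcP(\A)$ is the \emph{coderived category} in the
sense of Positselski.
\item $\AcB(\A)$ consists of the complexes $X$ with $\Htp(\A)(X,J) = 0$ for
every complex $J$ of injective objects. The quotient
$\Htp(\A)/\AcB(\A)$ is the \emph{coderived category} in the sense of
Becker.
\end{enumerate}
\end{defn}

Clearly $\AcP(\A) \subseteq \AcB(\A)$. Short exact sequences of complexes
become triangles in both quotients, so both classes are
$\Sigma$--thick in $\Comp(\A)$. We need the following known facts.

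\begin{prop} \label{prop:becker} \cite[\S 1.3]{Be}, \cite[\S 9]{PS}
Let $\A$ be a Grothendieck category with a generator $G$.
\begin{enumerate}
\item $\AcB(\A)$ is closed under transfinite extensions in $\Comp(\A)$.
\item Every object of $\AcB(\A)$ is a summand of a transfinite extension
of contractible complexes $\cdots \to 0 \to A = A \to 0 \to \cdots$, with
$A$ a quotient of $G$.
\item The functor $\Htp(\Inj\A) \to \Htp(\A)/\AcB(\A)$ is a triangle
equivalence, and these categories are well generated.
\end{enumerate}
\end{prop}

Parts (1) and (2) express that $\AcB(\A)$ is the left class of the
cotorsion pair generated by the complexes in (2), whose right class
consists of the complexes of injectives.

\smallskip

Next we fix notation for inverse systems. Let $\lambda$ be an infinite
regular cardinal. A \emph{$\lambda$--module} $M$ is a contravariant
functor from the ordered set $\lambda$ to abelian groups. We call the
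maps $M(\xi') \to M(\xi)$, $\xi \le \xi'$, restrictions. The
$\lambda$--modules are the modules over a ring with several objects, so
we can speak of projective and flat ones.

For $\delta \le \lambda$, let $I_\delta$ be the $\lambda$--module with value
$\Z$ at all $\xi < \delta$, value $0$ elsewhere, and identities as
non-trivial restrictions. The representable modules are
$P_\alpha = I_{\alpha+1}$. For a limit ordinal $\delta$, the module
$I_\delta = \bigcup_{\alpha<\delta} P_\alpha$ is flat, and it has projective
dimension at most $1$ if $\cf\delta = \omega$.

A chain $X = (X_\alpha \mid \alpha<\lambda)$ in an AB5 category, whose maps
need not be monic, determines a colimit preserving functor
$M \mapsto M \otimes X$ with $P_\alpha \otimes X = X_\alpha$. We have
$I_\delta \otimes X = \varinjlim_{\alpha<\delta} X_\alpha$. If $M$ is flat,
then $M \otimes X$ is a filtered colimit of finite coproducts of the
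$X_\alpha$. A short exact sequence of flat modules is a filtered colimit
of split ones, so it remains exact after applying $- \otimes X$.

\smallskip

Finally, we recall some set theory; see~\cite{Je,Ka}. We work in ZFC.
Let $\lambda$ be regular and uncountable, and let $\Reg$ be the set of
uncountable regular cardinals below $\lambda$. For $A \subseteq \lambda$ and
for a sequence $\vec A = (A_\xi \mid \xi<\lambda)$ of subsets of $\lambda$,
put
\begin{align*}
\Tr(A) &= \{\delta \in \Reg \mid A \cap \delta
   \text{ is stationary in } \delta\},\\
\Tr(\vec A) &= \{\delta \in \Reg \mid A_\xi \cap \delta
   \text{ is stationary in } \delta \text{ for all } \xi<\delta\}.
\end{align*}
We will often use that a set which is stationary in each member of a
stationary subset of $\Reg \cap \delta$ is stationary in $\delta$. A
\emph{normal} filter on $\lambda$ contains all clubs and is closed under
diagonal intersections, hence under intersections of fewer than
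$\lambda$ sets.

\begin{defn} \cite{BTW} \label{defn:mahlo}
An inaccessible cardinal $\lambda$ is \emph{greatly Mahlo} if there is a
proper normal filter $\F$ on $\lambda$ such that $\Tr(A) \in \F$ whenever
$A \in \F$.
\end{defn}

Such a filter contains $\Reg = \Tr(\lambda)$. Its existence therefore
makes $\lambda$ weakly inaccessible, and in $L$ the inaccessibility in
the definition is automatic. Every weakly compact cardinal is greatly
Mahlo~\cite{BTW}.

\begin{lem} \label{lem:H}
Let $\clH$ be the smallest family of subsets of $\lambda$ which contains
$\Reg$, and contains $\Tr(\vec A)$ whenever it contains every $A_\xi$. If
all members of $\clH$ are stationary, then $\lambda$ carries a proper
normal filter closed under $\Tr$.
\end{lem}

\begin{proof}
Every $A \in \clH$ satisfies $\Tr(A) \subseteq A$. This is trivial for
$\Reg$, and for $A = \Tr(\vec A)$ it follows from the remark on
stationary sets above. Hence, if all $A_\xi$ are in $\clH$, then
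$\Tr(\vec A)$ is contained in their diagonal intersection. So the sets
which contain $A \cap D$ for some $A \in \clH$ and some club $D$ form a
normal filter, which is proper by assumption. It is closed under
$\Tr$, because $\Tr(A) \in \clH$ and $\Tr(A \cap D)$ contains every limit
point of $D$ lying in $\Tr(A)$.
\end{proof}

\section{Tame cardinals}
\label{sec:tame}

Whether $\Sigma$--thick classes are closed under colimits of chains of
a given length can be tested on one module. This section makes the
reduction precise.

\begin{defn} \label{defn:tame}
For an infinite regular cardinal $\lambda$, let $\G_\lambda$ be the
smallest class of flat $\lambda$--modules which contains all $P_\alpha$,
is closed under isomorphisms and coproducts, and has the
two-out-of-three property for short exact sequences of flat modules.
We call $\lambda$ \emph{tame} if $I_\lambda \in \G_\lambda$.
\end{defn}

As before, $\G_\lambda$ is closed under summands, so it contains all
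projective modules. In particular $\omega$ is tame. The next lemma
lets us ignore errors of finite projective dimension.

\begin{lem} \label{lem:perfect}
Let $M$ be a bounded complex of flat $\lambda$--modules which is
quasi-isomorphic to a bounded complex of projectives. If all
components of $M$ but one belong to $\G_\lambda$, then so does the
remaining one.
\end{lem}

\begin{proof}
Take a quasi-isomorphism $P \to M$ from a bounded complex of
projectives. Its cone is a bounded exact complex of flat modules, so
its cycles are flat. Working inwards from both ends, we see that all
cycles lie in $\G_\lambda$. Hence all components of the cone do, and
$\G_\lambda$ is closed under summands.
\end{proof}

\begin{prop} \label{prop:transfer}
Let $\lambda$ be tame and let $X = (X_\alpha \mid \alpha<\lambda)$ be a chain
in an AB5 category. Let $\C$ be a class which contains all $X_\alpha$ and
is closed under isomorphisms and coproducts. Suppose that $\C$ has the
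two-out-of-three property for those short exact sequences whose terms
are filtered colimits of finite coproducts of the $X_\alpha$. Then
$\varinjlim X_\alpha \in \C$.
\end{prop}

\begin{proof}
The flat modules $M$ with $M \otimes X \in \C$ form a class with all the
properties listed in Definition~\ref{defn:tame}. So this class
contains $I_\lambda$.
\end{proof}

Every well-ordered chain has a last term or a cofinal subchain of
regular length. Moreover, a class closed under colimits of
well-ordered chains is closed under all filtered colimits, by the
argument of~\cite[1.5--1.7]{AR}. This gives:

\begin{cor} \label{cor:tame}
\begin{enumerate}
\item If all regular cardinals are tame, then every $\Sigma$--thick class
in an AB5 category is closed under filtered colimits.
\item If all regular cardinals below $\lambda$ are tame, then $\G_\lambda$ is
closed under colimits of chains of length less than $\lambda$. In
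particular, $I_\delta \in \G_\lambda$ for all $\delta<\lambda$.
\end{enumerate}
\end{cor}

We also record that tameness passes from $L$ to the universe.

\begin{lem} \label{lem:absolute}
If $\lambda$ is regular and $L$ satisfies that $\lambda$ is tame, then
$\lambda$ is tame.
\end{lem}

\begin{proof}
Coproducts and short exact sequences of $\lambda$--modules in $L$ remain
such in $V$. So do flat modules, by the equational criterion for
flatness. By induction on its construction, every member of
$\G_\lambda$ as computed in $L$ therefore belongs to $\G_\lambda$.
\end{proof}

\section{Coherent sequences and constructibility}
\label{sec:L}

We now prove that, in $L$, all regular cardinals below the first
greatly Mahlo cardinal are tame. The idea is to replace the linear
order $\lambda$ by forests with simpler branches. Throughout, $\lambda$ is
a fixed regular cardinal.

\begin{defn}
A \emph{coherent sequence} is a family $C = (C_\delta \mid \delta<\lambda)$
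such that $C_\delta$ is a closed subset of $\delta$, possibly empty or
bounded, and $C_\gamma = C_\delta \cap \gamma$ for every $\gamma \in C_\delta$.
Its \emph{support} is
$$ S(C) = \{\delta<\lambda \mid \cf\delta>\omega \text{ and }
   \sup C_\delta = \delta\}. $$
\end{defn}

Inclusions and intersections of coherent sequences are understood
termwise. An intersection $C \cap C'$ is again coherent, and
$S(C \cap C') = S(C) \cap S(C')$.

The module $\coprod_{\alpha<\lambda} P_\alpha$ has as its value at $\xi$ the
free abelian group on symbols $v_\alpha$ with $\xi \le \alpha<\lambda$. We
attach to $C$ the submodule $W(C)$ given by
$$ W(C)(\xi) = \langle v_\delta - v_\gamma \mid
   \delta<\lambda,\ \gamma \in C_\delta,\ \gamma \ge \xi \rangle. $$
Put $s_C(\delta) = \sup\{\gamma+1 \mid \gamma \in C_\delta\}$. Since $C_\delta$
is closed, this ordinal is $0$, a successor, or $\delta$.

\begin{lem} \label{lem:top}
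Let $C$ be coherent and let $Z \subseteq \lambda$ be disjoint from every
$C_\delta$. Let $C'$ be obtained by replacing $C_\delta$ with $\emptyset$ for
all $\delta \in Z$. Then $C'$ is coherent and
$$ W(C)/W(C') \cong \coprod_{\delta \in Z} I_{s_C(\delta)}. $$
\end{lem}

\begin{proof}
Coherence is clear. The projection onto $\coprod_{\delta \in Z} P_\delta$
maps $W(C)$ onto $\coprod_{\delta \in Z} I_{s_C(\delta)}$ and kills $W(C')$.
Conversely, take an element of $W(C)(\xi)$ in the kernel, and write it
as a combination of the generators. For each $\delta \in Z$, the
coefficients of the generators $v_\delta - v_\gamma$ add up to zero. Their
contribution is thus a combination of differences
$v_{\gamma'} - v_\gamma$ with $\xi \le \gamma<\gamma'$ and
$\gamma,\gamma' \in C_\delta$. These lie in $W(C')(\xi)$, since
$\gamma \in C_{\gamma'} = C'_{\gamma'}$.
\end{proof}

Let $C \rest \delta$ be obtained from $C$ by replacing $C_{\delta'}$ with
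$\emptyset$ for all $\delta' \ge \delta$. By the lemma, the modules
$W(C \rest \delta)$ form a filtration of $W(C)$ with quotients
$I_{s_C(\delta)}$. In particular, $W(C)$ is flat. This filtration is
compatible with inclusions of coherent sequences.

\begin{expl} \label{expl:club}
Let $D \subseteq \lambda$ be closed and unbounded. Put
$C^D_\delta = D \cap \delta$ for $\delta \in D$, and $C^D_\delta = \emptyset$
otherwise. Then $C^D$ is coherent, $S(C^D) \subseteq D$, and there is an
exact sequence
$$ 0 \to W(C^D) \to \coprod_{\alpha \in D} P_\alpha \to I_\lambda \to 0. $$
So $\lambda$ is tame as soon as $W(C^D) \in \G_\lambda$.
\end{expl}

The case $D = \lambda$ yields a known fact which we need later;
compare~\cite{Gi}.

\begin{lem} \label{lem:becker_colim}
For a Grothendieck category $\A$, the class $\AcB(\A)$ is closed under
filtered colimits in $\Comp(\A)$.
\end{lem}

\begin{proof}
We argue by induction on the regular length $\lambda$ of a chain $X$ in
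$\AcB(\A)$. The complex $W(C^\lambda) \otimes X$ is a transfinite extension
of the complexes $I_\delta \otimes X$, $\delta<\lambda$, which lie in
$\AcB(\A)$ by induction. Now use Proposition~\ref{prop:becker}(1) and
the exact sequence of Example~\ref{expl:club}.
\end{proof}

The next statement is a Mayer--Vietoris principle for supports.

\begin{lem} \label{lem:MV}
Let $C', C'' \subseteq C$ be coherent sequences with
$S(C) = S(C') \cup S(C'')$. If $W(C')$, $W(C'')$ and $W(C' \cap C'')$
belong to $\G_\lambda$, then so does $W(C)$.
\end{lem}

\begin{proof}
Consider the complex
$$ W(C' \cap C'') \longrightarrow W(C') \amalg W(C'')
   \longrightarrow W(C) $$
in degrees $-2,-1,0$, whose maps are the diagonal and the difference.
It has a filtration whose quotient at $\delta$ is
$$ I_{s_{C' \cap C''}(\delta)} \longrightarrow
   I_{s_{C'}(\delta)} \amalg I_{s_{C''}(\delta)} \longrightarrow
   I_{s_C(\delta)}. $$
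If $\delta \notin S(C)$, all terms here have projective dimension at most
$1$. Otherwise we may assume that $\delta \in S(C')$. Then
$I_{s_{C'}(\delta)} \to I_{s_C(\delta)}$ is an isomorphism and can be
cancelled. What remains is the map
$I_{s_{C' \cap C''}(\delta)} \to I_{s_{C''}(\delta)}$. It is an isomorphism if
$\delta \in S(C'')$, and a map between projective modules if not.

So every quotient has a projective resolution concentrated in degrees
$-3,\dots,0$. We splice these resolutions by transfinite induction, as
in the horseshoe lemma, taking unions at limit steps. This gives a
projective resolution of the whole complex in the same degrees, and
Lemma~\ref{lem:perfect} applies.
\end{proof}

A \emph{labelling} of $C$ is a function $\ell\colon \lambda \to \lambda$ such
that $\ell(\gamma) = \ell(\delta)$ whenever $\gamma \in C_\delta$. It is also a
labelling of every coherent sequence contained in $C$. For $\nu<\lambda$,
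let $C^{(\nu)}_\delta$ be $C_\delta$ if $\ell(\delta) = \nu$, and empty
otherwise. The sequences $C^{(\nu)}$ are coherent and involve disjoint
sets of ordinals, so
\begin{equation} \label{eq:split}
W(C) = \coprod_{\nu<\lambda} W(C^{(\nu)}).
\end{equation}

\begin{lem} \label{lem:bounded}
Suppose that all regular cardinals below $\lambda$ are tame. If $C$ has a
labelling $\ell$ with $\otp C_\delta<\ell(\delta)$ for all $\delta$, then
$W(C) \in \G_\lambda$.
\end{lem}

\begin{proof}
By~\eqref{eq:split}, we may assume that all $C_\delta$ have order type
less than a fixed $\nu<\lambda$. For $\eta \le \nu$, let $C^{<\eta}$ be
obtained by replacing the terms of order type at least $\eta$ with
$\emptyset$. The modules $W(C^{<\eta})$ form a filtration of $W(C)$ of
length $\nu$. By Lemma~\ref{lem:top}, its quotients are coproducts of
modules $I_\delta$ with $\delta<\lambda$. The claim follows from
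Corollary~\ref{cor:tame}(2) by induction on $\eta$.
\end{proof}

It remains to produce enough coherent sequences in $L$. We begin with
the singular ordinals, where we normalize Jensen's global square.
Normalizations of this kind are familiar in set theory
(compare~\cite{DS}), but we include the argument.

\begin{lem} \label{lem:square}
Assume $V=L$. There is a coherent sequence $Q$ whose support is the set
of all singular ordinals $\delta<\lambda$ of uncountable cofinality, and
which has a labelling $\ell$ with $\otp Q_\delta<\ell(\delta)$ for all
$\delta$.
\end{lem}

\begin{proof}
By Jensen's theorem (\cite[\S 5]{Jen}, \cite[Ch.~VI]{De}), one can assign
to each singular limit ordinal $\delta$ a club $J_\delta \subseteq \delta$ of
order type less than $\delta$, so that every limit point $\gamma<\delta$ of
$J_\delta$ is singular and satisfies $J_\gamma = J_\delta \cap \gamma$. Let
$C_\delta$ be the set of these limit points, and put $C_\delta = \emptyset$
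for all other ordinals. Then $C$ is coherent and has the required
support. Put $h(\delta) = \otp C_\delta$, so that $h(\delta)<\delta$ for
$\delta>0$.

Fix $\delta>0$, and let $c\colon h(\delta)+1 \to C_\delta \cup \{\delta\}$ be the
increasing enumeration. It is continuous, and $c(h(\gamma)) = \gamma$ for
all $\gamma \in C_\delta \cup \{\delta\}$. Let $n \ge 1$ be least such that the
iterate $\rho = h^n(\delta)$ does not lie in $C_\delta$. Then
$c^n(\rho) = \delta$, and $c^n$ is defined, increasing and continuous on
$\rho+1$. We set
$$ Q_\delta = \{c^n(i) \mid i<\rho,\ C_\delta \cap [i,\rho] = \emptyset\},
\qquad
\ell(\delta) = \min\bigl((C_\delta \cup \{\delta\}) \setminus \rho\bigr). $$
We also put $Q_0 = \emptyset$ and $\ell(0) = 1$. The set $Q_\delta$ is a closed
subset of $\delta$ contained in $C_\delta$, and
$\otp Q_\delta \le \rho<\ell(\delta)$.

Let $\gamma = c^n(i) \in Q_\delta$. For $1 \le m<n$ we have
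$h^m(\gamma) = c^{n-m}(i) \in C_\delta \cap \gamma = C_\gamma$, while
$h^n(\gamma) = i \notin C_\gamma$. So the construction at $\gamma$ uses the
same $n$, a restriction of $c$, and $i$ in place of $\rho$. As $C_\delta$
has no element in $[i,\rho]$, it follows that
$Q_\gamma = Q_\delta \cap \gamma$ and $\ell(\gamma) = \ell(\delta)$.

Finally, let $\delta \in S(C)$. Then $\cf h(\delta) = \cf\delta$. If
$h(\delta) \in C_\delta$, then $h(\delta)$ is singular and hence lies in $S(C)$
again. Repeating this, we get $\cf\rho = \cf\delta$. Since $C_\delta$ is
closed and $\rho \notin C_\delta$, all large $i<\rho$ satisfy
$C_\delta \cap [i,\rho] = \emptyset$. By continuity of $c^n$, the set
$Q_\delta$ is unbounded in $\delta$.
\end{proof}

For regular ordinals we use Skolem hulls, as in the easy case of
Jensen's characterization of weak compactness in $L$~\cite[\S 6]{Jen}.

\begin{lem} \label{lem:hull}
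Assume $V=L$, and let $\vec A = (A_\xi \mid \xi<\lambda)$ be a sequence of
subsets of $\lambda$. There is a coherent sequence $T$ with a labelling
$\ell$ such that
\begin{enumerate}
\item $\Reg \setminus \Tr(\vec A) \subseteq S(T)$;
\item $T_\delta \cap A_{\ell(\delta)} = \emptyset$ for all $\delta<\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $p_\delta = \{(\xi,\alpha) \in \delta \times \delta \mid \alpha \in A_\xi\}$.
Call $\delta$ \emph{marked} if there is $\beta>\delta$ such that $L_\beta$ is a
model of ZF without the power set axiom, contains $p_\delta$, and
satisfies:
\begin{quote}
$\delta$ is an uncountable regular cardinal, and $A_\xi \cap \delta$ is not
stationary in $\delta$ for some $\xi<\delta$.
\end{quote}
Every $\delta \in \Reg \setminus \Tr(\vec A)$ is marked, as $\beta = \delta^+$
shows. For marked $\delta$, let $\beta(\delta)$ be the least such $\beta$, and
let $\ell(\delta)$ be the least such $\xi$ in $L_{\beta(\delta)}$. Let
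$H_\delta(\gamma) \prec L_{\beta(\delta)}$ consist of the elements definable
from parameters in $\gamma \cup \{\delta,p_\delta\}$, and put
$$ T_\delta = \{\gamma<\delta \mid H_\delta(\gamma) \cap \delta = \gamma\}. $$
This set is closed in $\delta$. For unmarked $\delta$, put
$T_\delta = \emptyset$ and $\ell(\delta) = 0$.

Let $\gamma \in T_\delta$. By condensation, $H_\delta(\gamma)$ collapses to some
$L_{\bar\beta}$, and the collapse sends $\delta$ to $\gamma$ and $p_\delta$ to
$p_\gamma$. The minimality of $\beta(\delta)$ is expressible in
$L_{\beta(\delta)}$. So $\gamma$ is marked and $\beta(\gamma) = \bar\beta$. The
collapse sends $H_\delta(\gamma')$ onto $H_\gamma(\gamma')$ for
$\gamma'<\gamma$, whence $T_\gamma = T_\delta \cap \gamma$. The ordinal
$\ell(\delta)$ is definable from $\delta$ and $p_\delta$, so it is less than
$\gamma$ and equals $\ell(\gamma)$. Moreover, $H_\delta(\gamma)$ contains a club
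in $\delta$ disjoint from $A_{\ell(\delta)}$. As $\gamma$ is a limit point of
that club, $\gamma \notin A_{\ell(\delta)}$. This proves coherence and (2).

For (1), let $\delta$ be marked and of uncountable cofinality, and let
$\alpha<\delta$. For each formula, the ordinals below $\delta$ which it
defines from parameters in $\alpha \cup \{\delta,p_\delta\}$ form a set in
$L_{\beta(\delta)}$. This set is bounded in $\delta$, because $\delta$ is
regular there. There are countably many formulas, so
$H_\delta(\alpha) \cap \delta$ is bounded in $\delta$. Iterating $\omega$ times,
we find an element of $T_\delta$ above $\alpha$.
\end{proof}

Now we can prove the main result of this section.

\begin{thm} \label{thm:L}
Assume $V=L$. If $\lambda$ is regular and no cardinal $\kappa \le \lambda$ is
greatly Mahlo, then $\lambda$ is tame.
\end{thm}

\begin{proof}
By induction, we may assume that $\lambda$ is uncountable and that all
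smaller regular cardinals are tame. Let $Q$ be as in
Lemma~\ref{lem:square}. By Lemma~\ref{lem:bounded}, $W(C) \in \G_\lambda$
for every coherent $C \subseteq Q$. We prove the following for all $A$ in
the family $\clH$ of Lemma~\ref{lem:H}, by induction on the construction
of $A$:
\begin{equation} \label{eq:claim}
W(C) \in \G_\lambda \text{ for every coherent sequence } C
\text{ with } S(C) \cap A = \emptyset.
\end{equation}

If $A = \Reg$, then $S(C) \subseteq S(Q)$, and we apply Lemma~\ref{lem:MV}
with $C' = C'' = C \cap Q$.

Now let $A = \Tr(\vec A)$, where~\eqref{eq:claim} holds for each $A_\xi$.
Take $T$ and $\ell$ from Lemma~\ref{lem:hull}, and put $C' = C \cap Q$ and
$C'' = C \cap T$. Each element of $S(C)$ is singular or lies in
$\Reg \setminus A$, so $S(C) = S(C') \cup S(C'')$. Both $C'$ and
$C' \cap C''$ are contained in $Q$. By Lemma~\ref{lem:MV} it suffices to
show that $W(C'') \in \G_\lambda$, and by~\eqref{eq:split} it suffices to
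treat $B = (C'')^{(\nu)}$ for a single $\nu$.

No $B_\delta$ meets $A_\nu$. Let $B'$ be obtained by replacing $B_\delta$ with
$\emptyset$ for all $\delta \in A_\nu$. Then $S(B') \cap A_\nu = \emptyset$, so
$W(B') \in \G_\lambda$ by induction. By Lemma~\ref{lem:top} and
Corollary~\ref{cor:tame}(2), also $W(B)/W(B') \in \G_\lambda$. Hence
$W(B) \in \G_\lambda$, which proves~\eqref{eq:claim}.

Since $\lambda$ is not greatly Mahlo, Lemma~\ref{lem:H} gives $A \in \clH$
and a club $D$ disjoint from $A$. Then $W(C^D) \in \G_\lambda$
by~\eqref{eq:claim}, and $\lambda$ is tame by Example~\ref{expl:club}.
\end{proof}

Together with Lemma~\ref{lem:absolute}, this gives a statement which
does not assume $V=L$.

\begin{cor} \label{cor:alltame}
If there is no greatly Mahlo cardinal in $L$, then every regular
cardinal is tame.
\end{cor}

\section{Reflection of cocycles}
\label{sec:reflection}

We turn to the opposite case. In this section $\lambda$ is greatly Mahlo
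and $\F$ is a filter as in Definition~\ref{defn:mahlo}. ``Almost all''
means all elements of some set in $\F$. Our $\lambda$--modules now take
values in $\Ftwo$--vector spaces, and $P_\alpha$, $I_\delta$ stand for the
reductions modulo $2$ of the previous modules.

The invariant we would like to use is the derived inverse limit. It
vanishes on each $P_\alpha$ but not on $I_\lambda$. The difficulty is that
it need not commute with coproducts. We will show that it does so
after passing to suitable initial segments of $\lambda$.

For a complex $M$ of $\lambda$--modules and $\gamma \le \lambda$, define a
complex $\Gamma(\gamma,M)$ by
$$ \Gamma(\gamma,M)^n = \coprod_{q \ge 0}\
   \prod_{\alpha_0<\dots<\alpha_q<\gamma} M^{n-q}(\alpha_0). $$
Its differential is $D = d+\partial$, where $d$ comes from $M$ and
$$ (\partial c)(\alpha_0,\dots,\alpha_q) =
   \sum_{j=0}^q c(\alpha_0,\dots,\widehat{\alpha_j},\dots,\alpha_q), $$
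the term with $j=0$ being restricted from $\alpha_1$ to $\alpha_0$. The
functor $\Gamma(\gamma,-)$ is exact. Note that a cochain $c$ has only
finitely many non-zero components $c^q$. We say that $c$ has
\emph{height at most $m$} if $c^q = 0$ for $q>m$.

Let $\delta \le \lambda$ be regular and uncountable. A \emph{$\delta$--complex}
is a complex $M$ of $\lambda$--modules which vanishes at all $\xi \ge \delta$
and has at most $\delta$ non-zero elements. An \emph{exhaustion} of $M$ is
a continuous increasing chain of subcomplexes
$(M_\gamma \mid \gamma<\delta)$ with union $M$, such that $M_\gamma$ vanishes at
all $\xi \ge \gamma$ and has at most $|\gamma|+\aleph_0$ non-zero elements.
Exhaustions exist, and any two of them agree on a club. If
$\gamma<\delta$ is regular and uncountable, then $M_\gamma$ is a
$\gamma$--complex exhausted by the earlier terms. For every
$c \in \Gamma(\delta,M)$, the restriction $c \rest \gamma$ to tuples below
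$\gamma$ lies in $\Gamma(\gamma,M_\gamma)$ for club many $\gamma<\delta$.

\begin{defn}
A cocycle $c \in \Gamma(\delta,M)$ \emph{dies at $\gamma<\delta$} if
$c \rest \gamma$ is a coboundary of the complex $\Gamma(\gamma,M_\gamma)$. For
$A \subseteq \lambda$, we call $c$ \emph{$A$--null} if it dies at
stationarily many $\gamma \in A \cap \delta$.
\end{defn}

Being $A$--null depends neither on the exhaustion nor on the
representative of the cohomology class, and it is preserved by
morphisms of $\delta$--complexes. We also have the following transitivity
property:
\begin{equation} \label{eq:trans}
\parbox{0.8\textwidth}{if $c \rest \gamma \in \Gamma(\gamma,M_\gamma)$ is
$A$--null for stationarily many $\gamma \in \Reg \cap \delta$, then $c$ is
$A$--null.}
\end{equation}

Suppose that $M = \coprod_i M^i$, where $i$ is an index and not a
degree. We then use exhaustions compatible with the decomposition. For
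a finite set $F$ of indices, $c^F$ denotes the cochain obtained from $c$
by replacing its coordinates in $F$ with zero. The key lemma says that,
after enough reflections, a cocycle lives on finitely many summands.
We write $\Tr^m$ for the $m$--th iterate of $\Tr$.

\begin{lem} \label{lem:finite}
Let $\delta \le \lambda$ be regular and uncountable, and let
$B \subseteq \lambda$ be such that $\Tr^m(B) \cap \delta$ is stationary in
$\delta$. Let $M = \coprod_i M^i$ be a $\delta$--complex and
$c \in \Gamma(\delta,M)$ a cocycle of height at most $m$. Then for
stationarily many $\beta \in B \cap \delta$ there is a finite $F$ such that
$c^F$ dies at $\beta$.
\end{lem}

\begin{proof}
We use induction on $m$. If $m=0$, then $c^0(\alpha)$ is the restriction of
$c^0(\alpha')$ for $\alpha<\alpha'$. So the finite sets of indices at which
$c^0(\alpha)$ is non-zero increase with $\alpha$. They stabilize since
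$\cf\delta>\omega$, and $c^F = 0$ for some finite $F$.

Let $m>0$, and consider $\gamma \in \Tr^m(B) \cap \delta$ with
$c \rest \gamma \in \Gamma(\gamma,M_\gamma)$. There are stationarily many such
$\gamma$. So it suffices to show that the required $\beta$ form a
stationary subset of each of them.

Let $F_0$ be the finite set of indices at which $c^0(\gamma)$ is non-zero,
and put $e = c^{F_0}$. Then $e^0(\gamma) = 0$. Define
$b \in \Gamma(\gamma,M)$, of height at most $m-1$, by
$$ b^{q-1}(\alpha_0,\dots,\alpha_{q-1}) =
   e^q(\alpha_0,\dots,\alpha_{q-1},\gamma) \qquad (q \ge 1). $$
Evaluating the equation $De = 0$ at tuples which end in $\gamma$, and
using $e^0(\gamma) = 0$, we obtain $Db = e \rest \gamma$.

Let $N \subseteq M$ be the subcomplex generated by $M_\gamma$ and by the
coordinates of all values of $b$. It is a $\gamma$--complex, and both $N$
and $\bar N = N/M_\gamma$ inherit the decomposition of $M$. The image
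$\bar b \in \Gamma(\gamma,\bar N)$ of $b$ is a cocycle. For club many
$\beta<\gamma$, the exhaustions form an exact sequence
$$ 0 \to M_\beta \to N_\beta \to \bar N_\beta \to 0, $$
we have $b \rest \beta \in \Gamma(\beta,N_\beta)$, and the connecting
homomorphism sends the class of $\bar b \rest \beta$ to the class of
$e \rest \beta$. This homomorphism respects the decompositions.

The set $\Tr^{m-1}(B) \cap \gamma$ is stationary in $\gamma$. By induction,
for stationarily many $\beta \in B \cap \gamma$ there is a finite $F_1$ such
that $\bar b^{F_1}$ dies at $\beta$. If such a $\beta$ lies in the above
club, then $e^{F_1} = c^{F_0 \cup F_1}$ dies at $\beta$.
\end{proof}

\begin{defn}
A $\lambda$--complex $M$ is \emph{negligible} if, for each $A \in \F$ and for
almost all $\delta$, every cocycle in $\Gamma(\delta,M_\delta)$ is $A$--null.
\end{defn}

Here $\delta$ ranges over $\Reg \in \F$. The definition does not depend on
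the exhaustion, since $\F$ contains all clubs.

\begin{prop} \label{prop:negligible}
\begin{enumerate}
\item Totalizations of short exact sequences of $\lambda$--complexes are
negligible, and so are the modules $P_\alpha$.
\item Negligible complexes are closed under shifts, homotopy
equivalences, extensions, and coproducts of at most $\lambda$ complexes.
\item The module $I_\lambda$ is not negligible.
\end{enumerate}
\end{prop}

\begin{proof}
(1) If $\Gamma(\delta,M_\delta)$ is acyclic and $\delta \in \Tr(A)$, then all its
cocycles are $A$--null. So it suffices to check acyclicity for club
many $\delta$. A totalization is exhausted by totalizations, and these
give acyclic complexes because $\Gamma(\delta,-)$ is exact. For
$\delta>\alpha+1$, the complex $\Gamma(\delta,P_\alpha)$ is the relative cochain
complex of the simplex with vertex set $\delta$ modulo its face with
vertex set $\{\xi \mid \alpha<\xi<\delta\}$. It is acyclic.

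(2) Shifts are clear. Homotopy equivalences are clear too, because
given chain maps and homotopies preserve exhaustions on a club.

Let $0 \to M' \to M \to M'' \to 0$ be exact, with $M'$ and $M''$
negligible. Give $M'$ and $M''$ the exhaustions induced by one of $M$.
Fix $A \in \F$, and let $B \in \F$ be the set of those $\gamma \in \Reg$ for
which all cocycles in $\Gamma(\gamma,M'_\gamma)$ are $A$--null. For almost all
$\delta$, all cocycles in $\Gamma(\delta,M''_\delta)$ are $B$--null. Take such a
$\delta$ and a cocycle $c \in \Gamma(\delta,M_\delta)$. For stationarily many
$\gamma \in B \cap \delta$, the class of $c \rest \gamma$ comes from
$\Gamma(\gamma,M'_\gamma)$ and is therefore $A$--null. So $c$ is $A$--null
by~\eqref{eq:trans}.

Now let $M = \coprod_{i<\lambda} M^i$ with all $M^i$ negligible, and use the
exhaustion $M_\delta = \coprod_{i<\delta} M^i_\delta$. Fix $A \in \F$ and put
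$A_0 = \Tr(A)$. Let $A_{r+1}$ be the set of those $\delta \in \Reg$ for which
all cocycles in $\Gamma(\delta,M^i_\delta)$ are $A_r$--null, for every
$i<\delta$. By normality, $A_r \in \F$ for all $r<\omega$.

We claim that if $\delta \in A_r$, then every cocycle
$c \in \Gamma(\delta,M_\delta)$ with at most $r$ non-zero coordinates is
$A$--null. For $r=0$ this is the definition of $A_0$. If $r>0$, we select
one coordinate of $c$, non-zero if possible. It dies at stationarily
many $\gamma \in A_{r-1} \cap \delta$. After discarding a non-stationary set
of these $\gamma$, the cocycle $c \rest \gamma$ is cohomologous in
$\Gamma(\gamma,M_\gamma)$ to one with at most $r-1$ non-zero coordinates. The
claim follows by induction and~\eqref{eq:trans}.

Put $B = \bigcap_r A_r \in \F$. Almost all $\delta$ lie in
$\bigcap_m \Tr^{m+1}(B)$. For such $\delta$, Lemma~\ref{lem:finite} applies
to every cocycle $c \in \Gamma(\delta,M_\delta)$. So for stationarily many
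$\gamma \in B \cap \delta$, the cocycle $c \rest \gamma$ is cohomologous to one
with finitely many non-zero coordinates. By the claim
and~\eqref{eq:trans}, $c$ is $A$--null.

(3) The modules $I_\gamma$ form an exhaustion of $I_\lambda$. The complex
$\Gamma(\gamma,I_\gamma)$ vanishes in negative degrees, so the constant
cocycle $1$ of degree zero dies at no $\gamma>0$. Since $\F$ is proper,
$I_\lambda$ is not negligible.
\end{proof}

A complex of size $\lambda$ might be built from totalizations using much
larger complexes along the way. This causes no trouble.

\begin{cor} \label{cor:negligible}
Let $\A$ be the category of $\lambda$--modules over $\Ftwo$. Every
$\lambda$--complex $M \in \AcP(\A)$ is negligible.
\end{cor}

\begin{proof}
Choose a derivation of $M$. By this we mean a well-founded tree of
complexes with root $M$, in which each complex is a totalization or
arises from its immediate successors as a shift, a mapping cone, a
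coproduct, or a homotopy equivalent complex. Let $\theta$ be a large
regular cardinal. Take $\mathfrak M \prec H(\theta)$ of cardinality $\lambda$
which contains the derivation and includes $\lambda+1$. If a complex $N$
occurs at a node belonging to $\mathfrak M$, then $N \cap \mathfrak M$ is a
$\lambda$--complex. It arises by the same operation from the complexes
$N' \cap \mathfrak M$ at those successors which belong to $\mathfrak M$, or
it is a totalization if $N$ is. By induction and
Proposition~\ref{prop:negligible}, all these complexes are negligible.
Finally, $M \cap \mathfrak M = M$.
\end{proof}

We can now describe the counterexample. Let $R$ be the Boolean ring of
continuous functions from the compact ordinal space $\lambda+1$ to
$\Ftwo$. For $\alpha<\lambda$, let $f_\alpha$ be the characteristic function of
the interval $(\alpha,\lambda]$. The $f_\alpha$ together with $1$ form a basis
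of $R$, and $f_\alpha f_\beta = f_{\max(\alpha,\beta)}$.

The projective modules $Rf_\alpha$ form a chain under the maps
$Rf_\alpha \to Rf_\beta$ given by multiplication by $f_\beta$. Its colimit is
the residue field $k$ at the point $\lambda$. Let $X$ be the augmented bar
resolution of this colimit, with $k$ in degree zero:
$$ X: \qquad \cdots \to
   \coprod_{\alpha_0<\alpha_1<\alpha_2} Rf_{\alpha_0} \to
   \coprod_{\alpha_0<\alpha_1} Rf_{\alpha_0} \to
   \coprod_{\alpha_0} Rf_{\alpha_0} \to k \to 0. $$

\begin{thm} \label{thm:counter}
Let $\lambda$ be greatly Mahlo, and let $R$ and $X$ be as above. Then $X$
is a filtered colimit of contractible complexes and belongs to
$\AcB(\ModR)$, but it does not belong to $\AcP(\ModR)$.
\end{thm}

\begin{proof}
For $\beta<\lambda$, the bar resolution of the chain
$(Rf_\alpha \mid \alpha \le \beta)$, augmented by $Rf_\beta$, is contractible,
because this chain has a last term. The colimit of these complexes is
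$X$. So $X \in \AcB(\ModR)$ by Lemma~\ref{lem:becker_colim}.

For an $R$--module $M$, define a $\lambda$--module $M^\sharp$ by
$M^\sharp(\xi) = Mf_\xi$, with inclusions as restrictions. The functor
$M \mapsto M^\sharp$ is exact and preserves coproducts. We have
$$ k^\sharp = I_\lambda \qquad \text{and} \qquad
   (Rf_\alpha)^\sharp \cong \coprod_{\alpha \le \beta<\lambda} P_\beta, $$
the latter because the $f_\beta$ with $\beta \ge \max(\alpha,\xi)$ form a basis
of $Rf_\alpha f_\xi$.

Suppose that $X \in \AcP(\ModR)$. Then the $\lambda$--complex $X^\sharp$ is
negligible by Corollary~\ref{cor:negligible}. Let $Y$ be the quotient of
$X^\sharp$ by its degree zero term $I_\lambda$. The components of $Y$ are
coproducts of modules $P_\beta$. So the brutal truncations
$\sigma^{\ge -n}Y$, being bounded, are negligible by
Proposition~\ref{prop:negligible}. So is $Y$, which is homotopy
equivalent to their mapping telescope. But $I_\lambda$ is homotopy
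equivalent to a shift of the cone of $X^\sharp \to Y$. Hence $I_\lambda$ is
negligible, contrary to Proposition~\ref{prop:negligible}(3).
\end{proof}

\section{When do the two coderived categories agree?}
\label{sec:main}

It remains to put the two halves together. We include a statement
about the category $\Htp_{\mathrm{pac}}(\B)$ of pure acyclic complexes
over a finitely accessible additive category $\B$, which was studied
in~\cite{N1} and~\cite[\S 5]{St}.

\begin{thm} \label{thm:main}
Consider the following statements.
\begin{enumerate}
\item In every AB5 category, every $\Sigma$--thick class is closed under
filtered colimits.
\item $\AcP(\A) = \AcB(\A)$ for every Grothendieck category $\A$.
\item $\AcP(\ModR) = \AcB(\ModR)$ for every ring $R$.
\item The functor $\Htp(\Inj R) \to \Dco(\ModR)$ is a triangle equivalence
for every ring $R$.
\item For every finitely accessible additive category $\B$, the
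localizing subcategory of $\Htp(\B)$ generated by the totalizations of
degreewise pure short exact sequences is $\Htp_{\mathrm{pac}}(\B)$.
\end{enumerate}
If there is no greatly Mahlo cardinal in $L$, they all hold. If there
is a greatly Mahlo cardinal, they all fail, already for the modules
over a Boolean ring or the complexes of such modules.
\end{thm}

\begin{proof}
Suppose that $L$ has no greatly Mahlo cardinal. Then all regular
cardinals are tame by Corollary~\ref{cor:alltame}, and (1) is
Corollary~\ref{cor:tame}(1). Thus the $\Sigma$--thick class $\AcP(\A)$ is
closed under filtered colimits in $\Comp(\A)$, hence under transfinite
extensions. It contains all contractible complexes and is closed under
summands. Proposition~\ref{prop:becker}(2) now gives (2). Statement (3)
is a special case, and (4) follows by
Proposition~\ref{prop:becker}(3).

For (5), identify $\B$ with the category of flat modules over a small
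additive category, so that the pure exact sequences are the exact
ones; see~\cite[\S\S 4--5]{St}. Let $\C$ be the class of complexes lying
in the localizing subcategory in question. It consists of pure acyclic
complexes, and it has the two-out-of-three property for short exact
sequences of complexes of flat modules. By
Proposition~\ref{prop:transfer}, it is closed under filtered colimits.
Every pure acyclic complex of flat modules is a filtered colimit of
contractible complexes of projectives~\cite[Theorem~8.6]{N1}, so it
belongs to $\C$.

Now suppose that a greatly Mahlo cardinal exists, and take $R$ and $X$
from Theorem~\ref{thm:counter}. That theorem refutes (1), (2) and (3).
It also refutes (5) for $\B = \ModR$, since every exact sequence of
modules over a Boolean ring is pure. Finally, a complex $J$ of
injectives is right orthogonal to $\AcP(\ModR)$, so
$$ \Dco(\ModR)(X,J) = \Htp(\ModR)(X,J) = 0. $$
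As $X$ is non-zero in $\Dco(\ModR)$, it is not isomorphic there to any
such $J$. So (4) fails.
\end{proof}

\begin{cor} \label{cor:equicon}
\begin{enumerate}
\item If ZFC is consistent, it is consistent that the two coderived
categories agree for all Grothendieck categories.
\item Under $V=L$, they differ for some ring if and only if there is a
greatly Mahlo cardinal.
\item Over ZFC, the existence of a ring for which they differ is
equiconsistent with the existence of a greatly Mahlo cardinal.
\end{enumerate}
\end{cor}

\begin{proof}
Parts (2) and (3) are immediate from the theorem. For (1), use $L$ if
it has no inaccessible cardinal. Otherwise use $L_\kappa$, where $\kappa$
is the least inaccessible cardinal of $L$.
\end{proof}

\begin{rem}
(1) Becker proves the analogue of Proposition~\ref{prop:becker}(2) for
curved dg modules~\cite[\S 1.3]{Be}. So if $L$ has no greatly Mahlo
cardinal, the same argument shows that the two coderived categories
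agree for all curved dg rings.

(2) Under $V=L$, the ring in Theorem~\ref{thm:counter} has the smallest
possible cardinality when $\lambda$ is the least greatly Mahlo cardinal.
Indeed, let $|R|<\lambda$ and put $\kappa = (|R|+\aleph_0)^+$, so that
$\kappa<\lambda$. The complexes in Proposition~\ref{prop:becker}(2) are
$\kappa$--presentable. A transfinite extension of them can be rearranged
into one of length at most $\kappa$ whose quotients are coproducts of
them~\cite{En,St2}. Only the tameness of the regular cardinals up to
$\kappa$ is then needed, and Theorem~\ref{thm:L} provides it.
\end{rem}

We close with an application to finiteness conditions. A module $M$ is
of type $\mathrm{FP}_\infty$, that is, it has a resolution by finitely
generated projectives, if and only if all $\Ext^n_R(M,-)$ commute with
filtered colimits~\cite{Br}. For modules of finite projective
dimension, Strebel~\cite{Str} showed that direct sums suffice. In
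general this depends on set theory.

\begin{prop} \label{prop:ext}
\begin{enumerate}
\item Suppose that there is no greatly Mahlo cardinal in $L$. If
$\Ext^n_R(M,-)$ commutes with direct sums for all $n \ge 0$, then $M$ is
of type $\mathrm{FP}_\infty$.
\item Suppose that $\lambda$ is weakly compact, and let $R$ and $k$ be as
in Section~\ref{sec:reflection}. Then $\Ext^n_R(k,-)$ commutes with
direct sums for all $n \ge 0$, but $k$ is not finitely presented.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Fix a regular cardinal $\kappa$. In the AB5 category of chains
$N = (N_\alpha \mid \alpha<\kappa)$ of modules, consider those $N$ for which
$$ \varinjlim \Ext^n_R(M,N_\alpha) \longrightarrow
   \Ext^n_R(M,\varinjlim N_\alpha) $$
is bijective for all $n$. They form a $\Sigma$--thick class containing
the eventually constant chains. Every chain $N$ is the colimit over
$\beta<\kappa$ of the eventually constant chains
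$(N_{\min(\alpha,\beta)} \mid \alpha<\kappa)$. By Theorem~\ref{thm:main}(1), the
class contains all chains. So all $\Ext^n_R(M,-)$ commute with filtered
colimits, and~\cite{Br} applies.

(2) The kernel of $R \to k$ is not finitely generated, so $k$ is not
finitely presented. The bar resolution shows that
$\Ext^n_R(k,N) = H^n\Gamma(\lambda,N^\sharp)$. Let $N = \coprod_i N^i$, and let
$c \in \Gamma(\lambda,N^\sharp)$ be a cocycle. We must show that $c^F$ is a
coboundary for some finite $F$. The values of $c$ lie in a
$\lambda$--complex $M = \coprod_i M^i$ with $M^i \subseteq (N^i)^\sharp$.

Let $\F$ be the $\Pi^1_1$--indescribable filter on $\lambda$. It is proper
and normal~\cite[\S 6]{Ka}, and it is closed under $\Tr$ because
stationarity is a $\Pi^1_1$ property. Suppose that no $c^F$ is a
coboundary in $\Gamma(\lambda,M)$. After coding $M$ and $c$ as subsets of
$V_\lambda$, this is a $\Pi^1_1$ statement. So the set $B$ of those $\beta$
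at which no $c^F$ dies belongs to $\F$. Then $\Tr^n(B)$ is stationary,
and Lemma~\ref{lem:finite} with $\delta = \lambda$ gives a contradiction.
\end{proof}

\end{document}
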